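\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}

\title{Dirichlet's theorem on rectifiable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine how smooth a planar curve has to be for the theorem of Davenport and Schmidt to hold along it. If $\omega$ is a modulus of continuity with $\int_0^1 \omega(t)\frac{dt}{t}=\infty$, we construct a $C^{1,\omega}$ curve on which almost every point is totally irrational and singular. Conversely, if the integral converges, then Dirichlet's theorem cannot be improved at almost any totally irrational point of any $C^{1,\omega}$ curve. No curvature is assumed. We also give a sharp integral test for the rates of uniform approximation that can hold on a subset of positive length of a rectifiable curve.
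\end{abstract}

\section{Introduction}

By Dirichlet's theorem, for every $x\in\R^2$ and $X\ge1$, the inequalities
\begin{equation}
\label{eq:dirichlet}
\|m\cdot x\|\le \frac{\eps}{X^2},\qquad 0<|m|_\infty\le X,
\end{equation}
have a solution $m\in\Z^2$ when $\eps=1$. Here, $\|\cdot\|$ is the distance to the nearest integer. One calls $x$ {\em Dirichlet improvable} if for some $\eps<1$, there is a solution for all large $X$, and {\em singular} if this is true for every $\eps>0$. Points on rational lines are singular for trivial reasons. The remaining points are called {\em totally irrational}\/.

Totally irrational singular points exist by a construction of Khintchine \cite{khintchine}, and Cheung \cite{cheung} showed that they form a set of Hausdorff dimension $4/3$. Nevertheless, Davenport and Schmidt \cite{DS} proved that the Dirichlet improvable points have zero area. They also began the study of the corresponding problem on curves: is almost every point of a given curve non-improvable?

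The first results ruled out small values of $\eps$. They were obtained for the parabola in \cite{DS}, for $C^3$ curves with non-vanishing curvature by Baker \cite{baker}, and for a wide class of measures by Kleinbock and Weiss \cite{KW}. Shah \cite{shah} ruled out every $\eps<1$ for non-degenerate analytic curves in any dimension. His theorem was extended to planar $C^2$ curves with non-vanishing curvature by Shi and Weiss \cite{shi-weiss}, and to smooth non-degenerate manifolds by Shah and Yang \cite{shah-yang}. At the other extreme, Kleinbock, de Saxc\'e, Shah and Yang \cite{KSSY} reached the same conclusion for every line which is not rational.

Since curved arcs and straight lines behave alike, one might expect rational lines to be the only obstruction on an arbitrary $C^1$ curve. To our knowledge, the problem has remained open below $C^2$, as well as for general curves whose curvature vanishes on a set of positive length. We show that the expectation is false, and find the exact amount of smoothness which makes it true.

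By a {\em modulus of continuity}, we mean a continuous, concave, non-decreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$ and $\omega(1)=1$. A curve is of class $C^{1,\omega}$ if it is locally the graph of a function $f$ with $|f'(s)-f'(s')|\le C\omega(|s-s'|)$.

\begin{theorem}
\label{smoothness}
Let $\omega$ be a modulus of continuity. If
$$
\int_0^1\frac{\omega(t)}{t}\,dt=\infty,
$$
then there is a $C^{1,\omega}$ curve in $\R^2$ on which almost every point is totally irrational and singular. Conversely, if
$$
\int_0^1\frac{\omega(t)}{t}\,dt<\infty,
$$
then the totally irrational Dirichlet improvable points have zero length on every $C^{1,\omega}$ curve in $\R^2$.
\end{theorem}

In particular, the set of totally irrational singular points is not purely unrectifiable. To measure how singular a typical point of a rectifiable curve can be, we let $\eps$ depend on $X$. For a non-increasing function $\eps:[1,\infty)\to(0,1]$, let $D(\eps)$ be the set of totally irrational points for which (\ref{eq:dirichlet}), with $\eps=\eps(X)$, is solvable for all large $X$.

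\begin{theorem}
\label{rates}
If
$$
\int_1^\infty\frac{\eps(X)}{X}\,dX=\infty,
$$
then there is a $C^1$ curve on which almost every point belongs to $D(\eps)$. Conversely, if the integral converges, then $\mathcal H^1(D(\eps)\cap\gamma)=0$ for every rectifiable curve $\gamma\subset\R^2$.
\end{theorem}

The construction works in all dimensions. For each $n\ge2$, it gives a $C^1$ hypersurface in $\R^n$ on which almost every point is totally irrational and singular, see Theorem \ref{construction}. We prove the converse statements only in the plane.

\subsection*{Example 1: Convex curves}

A convex function agrees with a $C^2$ function outside a set of arbitrarily small measure \cite{alberti}, and a strictly convex curve has only countably many points on rational lines. By Theorem \ref{smoothness}, almost every point of a strictly convex curve is non-improvable. This includes primitives of strictly increasing singular functions, whose graphs have zero curvature almost everywhere.

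\subsection*{Example 2: Logarithmic scales}

If $\omega(t)\asymp(\log 1/t)^{-a}$ near $0$, then curves with almost every point totally irrational and singular exist in the class $C^{1,\omega}$ precisely when $a\le1$. Similarly, the right side of (\ref{eq:dirichlet}) can be replaced by $X^{-2}(\log X)^{-b}$ on a set of totally irrational points of positive length in some rectifiable curve precisely when $b\le1$.

\section{Background on lattices}
\label{sec:background}

In this section, we fix notation and collect the facts from homogeneous dynamics that we need.

Let $\mathcal L_d$ be the space of lattices in $\R^d$ of covolume 1. By Mahler's criterion, a subset of $\mathcal L_d$ is precompact if and only if the non-zero vectors of its members are bounded away from $0$. The same is true with dual lattices in place of the lattices themselves. For $x\in\R^2$ and $t\in\R$, define linear maps of $\R^2\times\R$ by
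$$
u(x)(y,q)=(y-qx,\,q),\qquad a_t(y,q)=(e^ty,\,e^{-2t}q).
$$
They satisfy $a_tu(x)=u(e^{3t}x)a_t$. Following Dani \cite{dani}, we associate to $x$ the trajectory $\Lambda_t(x)=a_tu(x)\Z^3$. The dual of $\Lambda_t(x)$ is
\begin{equation}
\label{eq:dual}
\bigl\{\bigl(e^{-t}m,\ e^{2t}(m\cdot x+m_0)\bigr):\ m\in\Z^2,\ m_0\in\Z\bigr\}.
\end{equation}
We write $\Omega(x)\subset\mathcal L_3$ for the set of limit points of $\Lambda_t(x)$ as $t\to+\infty$. It is closed and $a_t$-invariant. We say that $x$ {\em diverges on average} if for every compact subset of $\mathcal L_3$, the proportion of times $t\in[0,T]$ that $\Lambda_t(x)$ spends in it tends to $0$.

If $\Omega(x)=\mathcal L_3$, then $x$ is not Dirichlet improvable. Indeed, let $c<1$. When $\Lambda_t(x)$ is close enough to $\Z^3$, the lattice (\ref{eq:dual}) has no non-zero vector in $[-c,c]^3$, so that (\ref{eq:dirichlet}) has no solution with $X=ce^t$ and $\eps=c^3$.

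The first fact follows from the equidistribution of expanding horospheres:

\begin{lemma}[\textnormal{\cite[Section 2.2]{KM}}]
\label{horospheres}
If a closed $a_t$-invariant subset of $\mathcal L_3$ contains an orbit $u(\R^2)\Lambda$, then it is all of $\mathcal L_3$.
\end{lemma}

The second is Ratner's orbit closure theorem:

\begin{lemma}[\textnormal{\cite{ratner}}]
\label{ratner}
Let $U\subset\SL_3(\R)$ be a one-parameter unipotent subgroup and $\Lambda\in\mathcal L_3$. There is a closed connected subgroup $S\supset U$ such that $\overline{U\Lambda}=S\Lambda$, and this orbit carries an $S$-invariant probability measure.
\end{lemma}

The third concerns the horocycle flow $n_b(y_1,y_2)=(y_1+by_2,\,y_2)$ on $\mathcal L_2$. By Hedlund's theorem \cite{hedlund}, a lattice without non-zero horizontal vectors has a dense orbit. A lattice with a primitive horizontal vector of length $R$ has a closed orbit of period $R^2$, and these orbits equidistribute as $R\to\infty$ \cite{sarnak}. Therefore:

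\begin{lemma}
\label{horocycles}
For every non-empty open set $\mathcal O\subset\mathcal L_2$, there is an $R\ge1$ such that the orbit $\{n_b\Delta:b\in\R\}$ meets $\mathcal O$ whenever $\Delta$ has no non-zero horizontal vector of length less than $R$.
\end{lemma}

\section{Graphs of singular points}
\label{sec:construction}

In this section, we work in $\R^n$, $n\ge2$. Set $\psi(X)=\eps(X)X^{-n}$. Let $D_n(\eps)$ be the set of points $x\in\R^n$ which lie on no rational affine hyperplane and for which $\|m\cdot x\|\le\psi(X)$ has a solution $m\in\Z^n$, $0<|m|_\infty\le X$, for all large $X$. Let $Q=(0,1)^{n-1}$.

\begin{theorem}
\label{construction}
If
$$
\int_1^\infty\eps(X)\,\omega(1/X)^{n-1}\,\frac{dX}{X}=\infty,
$$
then there is a function $f\in C^{1,\omega}(\R^{n-1})$ such that $(s,f(s))\in D_n(\eps)$ for almost every $s\in Q$.
\end{theorem}

This implies the first halves of Theorems \ref{smoothness} and \ref{rates}. If $\omega$ is given, we take $\eps(X)=\bigl(1+\int_1^X\omega(1/y)\frac{dy}{y}\bigr)^{-1}$, which tends to $0$. If $\eps$ is given, we take $\omega$ to be the least concave majorant of $\bigl(1+\int_1^{1/t}\eps(y)\frac{dy}{y}\bigr)^{-1}$ on $(0,1]$, extended by $1$ for $t\ge1$.

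As in Khintchine's construction \cite{khintchine} and its generalizations \cite{KMW}, we repeatedly pass from one rational hyperplane to another, very close to where they cross. The new point is that the crossings are plentiful enough for almost all of the hyperplane to be replaced at once, with only a small change of slope.

We measure perturbations in the norm
$$
\|\varphi\|_\omega=\sup|\varphi|+\sup|\nabla\varphi|+\sup_{s\ne s'}\frac{|\nabla\varphi(s)-\nabla\varphi(s')|}{\omega(|s-s'|)}.
$$
Given $0<\theta<1$, fix a smooth function $\chi$ with compact support in the open unit ball, which equals $1$ on a concentric closed ball containing the fraction $1-\theta/2$ of the volume. Suppose that a smooth function $G$ satisfies
$$
|G|\le M\ell,\qquad|\nabla G|\le M,\qquad|\nabla^2G|\le M/\ell
$$
on a ball $B(s_0,\ell)$ with $\ell\le1$. By concavity, $\min(1,t/\ell)\le\omega(t)/\omega(\ell)$, and so
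\begin{equation}
\label{eq:bump}
\Bigl\|\chi\Bigl(\frac{\cdot-s_0}{\ell}\Bigr)G\Bigr\|_\omega\le C_\theta\,\frac{M}{\omega(\ell)}.
\end{equation}
A sum of such bumps over disjoint balls has norm at most four times the largest of their norms.

A {\em flat piece} of a function $f\in C_c^\infty(\R^{n-1})$ is a pair $(B,b)$, where $B\subset Q$ is a closed ball, $b$ is a positive integer, and $bf$ agrees on $B$ with an affine function with integer coefficients. The first lemma creates flat pieces, while the second tilts them. In both, we assume the hypothesis of Theorem \ref{construction}.

\begin{lemma}
\label{flatten}
Let $f\in C_c^\infty(\R^{n-1})$, $V\subset Q$ be open and $0<\theta<1$. There is a $\varphi\in C_c^\infty(V)$ with $\|\varphi\|_\omega\le\theta$ such that $V$ is covered, up to measure $\theta$, by finitely many disjoint flat pieces of $f+\varphi$ contained in $V$.
\end{lemma}

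\begin{proof}
The ratio $\ell/\omega(\ell)$ is monotone. It tends to $0$ with $\ell$, for otherwise the integral in Theorem \ref{construction} would converge. Cover $V$ up to measure $\theta/2$ by finitely many disjoint small closed balls in $V$. On a ball of radius $\ell$, Taylor's formula gives an affine function $A$ with rational coefficients such that $G=A-f$ satisfies the bounds above with $M=C_f\ell$. Let $\varphi$ be the sum of the corresponding bumps. By (\ref{eq:bump}), $\|\varphi\|_\omega\le\theta$ if the balls are small enough.
\end{proof}

\begin{lemma}
\label{tilt}
Let $(B,b)$ be a flat piece of $f$, $Z\subset\Q^{n-1}$ be finite and $0<\theta<1$. There is a smooth $\varphi$, supported in the interior of $B$, with $\|\varphi\|_\omega\le\theta$, such that $B$ is covered up to measure $\theta$ by finitely many disjoint flat pieces $(B_i,b_i)$ of $f+\varphi$ with $B_i\subset B$, $b_i>b$ and
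$$
b\,|\varphi|\le\tfrac12\,\psi(b_i),\qquad\nabla(f+\varphi)\notin Z\qquad\text{on }B_i.
$$
\end{lemma}

\begin{proof}
Let $c=\bigl(2nb(2b)^n\bigr)^{-1}$ and let $0<\theta'<1$ be small. For $N\ge1$, set
$$
\beta_N=\theta'\,\omega(N^{-n-1}),\qquad\ell_N=c\,\eps(N^{n+1})\,\beta_N^{\,n-1}N^{-n}.
$$
The sequence $N\ell_N$ is non-increasing, and $\sum N^{n-2}\cdot N\ell_N=\infty$ by the hypothesis. By the Khintchine--Groshev theorem \cite{sprindzuk}, for almost every $s_0\in\R^{n-1}$, there are infinitely many $(q,p)\in\Z^{n-1}\times\Z$ with
\begin{equation}
\label{eq:groshev}
|q\cdot s_0-p|\le N\ell_N,\qquad N=|q|_\infty\ge1.
\end{equation}
By the Borel--Cantelli lemma, for almost every $s_0$, only finitely many of them have $|q\cdot s_0-p|\le N^{-n}$. All the others satisfy $\ell_N\ge N^{-n-1}$. By Vitali's covering theorem, we can cover $B$ up to measure $\theta/2$ by finitely many disjoint closed balls $B(s_0,\ell_N)$ in its interior, for which (\ref{eq:groshev}) holds, $\ell_N\ge N^{-n-1}$ and $N$ is as large as we please.

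On such a ball, set
$$
j=\lceil N/\beta_N\rceil,\qquad G(s)=\frac{q\cdot s-p}{j}.
$$
Then $|G|\le n\beta_N\ell_N$ and $|\nabla G|\le n\beta_N$. Let $\varphi$ be the sum of the corresponding bumps. As $\beta_N\le\theta'\omega(\ell_N)$, the estimate (\ref{eq:bump}) gives $\|\varphi\|_\omega\le\theta$ for small $\theta'$.

The smaller ball $B_i$ on which the cutoff equals $1$ is a flat piece of $f+\varphi$ with $b_i=bj$. The gradient on $B_i$ has moved by the non-zero vector $q/j$, which tends to $0$ as $N\to\infty$. Hence, it avoids $Z$ for large $N$. Finally, $\ell_N\ge N^{-n-1}$ forces $\beta_N\ge1/N$, so that $b_i\le2bN/\beta_N\le N^{n+1}$ for large $N$. Consequently, on $B_i$,
$$
b\,|\varphi|\,\le\,nb\,\beta_N\ell_N\,=\,\frac12\,\eps(N^{n+1})\Bigl(\frac{\beta_N}{2bN}\Bigr)^n\,\le\,\frac12\,\psi(b_i).
$$
The proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{construction}]
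Enumerate $\Q^{n-1}$ and let $Z_k$ consist of the first $k$ vectors. We construct functions $f_k$ and finite families $\mathcal P_k$ of disjoint flat pieces of $f_k$, starting from $f_0=0$, $\mathcal P_0=\varnothing$ and $\theta_1=1/2$.

At stage $k$, we first apply Lemma \ref{flatten} in the complement of the pieces of $\mathcal P_{k-1}$. We then apply Lemma \ref{tilt} with $Z=Z_k$ to every piece, old or new, and call the resulting pieces its {\em children}\/. Let $f_k$ be the function obtained and $\mathcal P_k$ be the family of all children. Taking the parameters in the two lemmas small, we ensure that $\|f_k-f_{k-1}\|_\omega\le\theta_k$ and that $\mathcal P_k$ covers $Q$ up to measure $2^{-k}$. We then choose $0<\theta_{k+1}\le\theta_k/2$ so small that
\begin{equation}
\label{eq:margins}
2b\,\theta_{k+1}\le\tfrac12\,\psi(b'),\qquad 2\theta_{k+1}<\dist\bigl(\nabla f_k|_{B'},\,Z_k\bigr),
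\end{equation}
whenever $(B',b')\in\mathcal P_k$ is a child of $(B,b)$.

The functions $f_k$ converge to a function $f\in C^{1,\omega}$, with $\|f-f_k\|_\omega\le2\theta_{k+1}$ and $\|f_k\|_\omega\le1$. By the Borel--Cantelli lemma, almost every $s\in Q$ lies in a piece $(B_k,b_k)\in\mathcal P_k$ for all large $k$. Each of these pieces is a child of the preceding one, so $b_k$ increases to infinity. Let $x=(s,f(s))$ and $m_k=b_k\bigl(-\nabla f_k(s),1\bigr)\in\Z^n$. Then $|m_k|_\infty=b_k$ and
$$
\|m_k\cdot x\|\,\le\,b_k|f(s)-f_k(s)|\,\le\,b_k|f_{k+1}(s)-f_k(s)|+2b_k\theta_{k+2}\,\le\,\psi(b_{k+1}).
$$
Thus, $m_k$ is a solution for every $X\in[b_k,b_{k+1}]$.

It remains to check that the graph meets each rational hyperplane in a null set. This is clear for vertical hyperplanes. If $A$ is an affine function with rational coefficients, then $\nabla f=\nabla A$ almost everywhere on $\{f=A\}$. However, the second inequality in (\ref{eq:margins}) shows that $\nabla f\notin\Q^{n-1}$ almost everywhere in $Q$.
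\end{proof}

\section{Rectifiable curves}
\label{sec:rectifiable}

We now return to the plane. In this section, we finish the proof of Theorem \ref{rates} and show that on a rectifiable curve, a typical trajectory can fail to be dense only by spending almost all of its time near infinity:

\begin{theorem}
\label{alternative}
For $\mathcal H^1$ almost every point $x$ of a rectifiable curve in $\R^2$, either $\Omega(x)=\mathcal L_3$ or $x$ diverges on average.
\end{theorem}

Up to a set of zero length, a rectifiable curve is covered by countably many $C^1$ graphs over the coordinate axes. Since the two coordinates play symmetric roles, we may assume from now on that the curve is a graph
$$
x(s)=(s,f(s)),\qquad s\in I,
$$
where $I$ is a compact interval and $f\in C^1$. Implicit constants may depend on the curve.

\subsection*{Rational points near the curve}

Let $r\in\Q^2$ have least common denominator $q=q(r)$. The lattice
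$$
M_r=\{m\in\Z^2:\ m\cdot r\in\Z\}
$$
has index $q$ in $\Z^2$. It is dual to the Farey lattice used in \cite{cheung}. By Minkowski's second theorem, its Euclidean successive minima satisfy $\lambda_1(r)\lambda_2(r)\le2q$. Hence,
\begin{equation}
\label{eq:rho}
\rho(r):=\frac{\lambda_1(r)}{q^2}\ \le\ \min\biggl(\frac{2}{q\lambda_2(r)},\ \frac{4}{\lambda_1(r)^3}\biggr).
\end{equation}
For $X\ge1$ and $\kappa>0$, define
$$
\mathcal B(X,\kappa)=\biggl\{s\in I:\ |x(s)-r|\le\frac{\kappa}{q(r)X}\ \text{ for some }r\in\Q^2\text{ with }\lambda_2(r)\le X\biggr\}.
$$

\begin{lemma}
\label{rational-points}
{\em (i)} We have $|\mathcal B(X,\kappa)|\lesssim\kappa$.

{\em (ii)} If $\int_0^1\omega(t)\frac{dt}{t}<\infty$, then for almost every $s\in I$,
$$
\frac{|x(s)-r|}{\rho(r)\,\omega(\rho(r))}\to\infty\qquad\text{as }\rho(r)\to0.
$$
\end{lemma}

\begin{proof}
Consider a family of disjoint open disks of radii at most $1$, and scale each about its center by a factor $\kappa$. The set of $s$ for which $x(s)$ lies in one of the closed scaled disks has measure $\lesssim\kappa$. Indeed, we may assume that $\kappa\le1/2$, and then each disk whose smaller copy meets the graph contains an arc of length comparable to its radius.

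Let $r\ne\tilde r$ be rational points. The lattice $M_{\tilde r}$ contains two independent vectors of length at most $\lambda_2(\tilde r)$. For one of them, $m\cdot(r-\tilde r)$ is a non-zero multiple of $1/q(r)$. Thus,
\begin{equation}
\label{eq:separation}
|r-\tilde r|\ge\frac{1}{q(r)\lambda_2(\tilde r)}.
\end{equation}
In particular, the open disks $B\bigl(r,1/(2q(r)X)\bigr)$ with $\lambda_2(r)\le X$ are disjoint. This proves (i).

Multiplying (\ref{eq:separation}) by the same inequality with $r$ and $\tilde r$ exchanged, we get $|r-\tilde r|\ge\frac12\sqrt{\rho(r)\rho(\tilde r)}$. The open disks $B(r,2^{-k-3})$ with $2^{-k-1}<\rho(r)\le2^{-k}$ are therefore disjoint. For any $C>0$, the set of $s$ such that $|x(s)-r|\le C\rho(r)\omega(\rho(r))$ for one of these points has measure $\lesssim C\omega(2^{-k})$. As $\sum\omega(2^{-k})<\infty$, (ii) follows from the Borel--Cantelli lemma.
\end{proof}

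\begin{proof}[Proof of Theorem \ref{rates}]
Only the convergence case remains. Suppose that $x=x(s)\in D(\eps)$. For large $k$, choose $(m_k,c_k)\in\Z^2\times\Z$ with $0<|m_k|_\infty\le2^k$ such that $v_k=m_k\cdot x+c_k$ satisfies $|v_k|\le\eps(2^k)4^{-k}$. Since $v_k\to0$ and $x$ is totally irrational, the cross product
$$
(p,q)=(m_k,c_k)\times(m_{k+1},c_{k+1})\in\Z^2\times\Z
$$
is non-zero for infinitely many $k$. Here, $q=\det(m_k,m_{k+1})$ and
$$
|p-qx|=|v_{k+1}m_k-v_km_{k+1}|\le4\,\eps(2^k)\,2^{-k}.
$$
For large $k$, the right side is less than $1$, which rules out $q=0$. The point $r=p/q$ has $q(r)\le|q|$, and $m_k,m_{k+1}$ are independent vectors in $M_r$. Hence,
$$
s\in\mathcal B\bigl(2^{k+2},\,16\,\eps(2^k)\bigr)
$$
for infinitely many $k$. Since $\sum\eps(2^k)<\infty$, Lemma \ref{rational-points}(i) shows that such $s$ form a null set.
\end{proof}

\subsection*{Tangent lines and limit sets}

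Shah \cite{shah} showed that limits of expanding measures on smooth curves are invariant under a unipotent group, which is supplied by the tangent. The next lemma is a pointwise version for limit sets. Its proof is the blow-up argument which shows that sets porous on lines are purely unrectifiable, see \cite[Section 1]{IV}.

\begin{lemma}
\label{tangent}
For almost every $s\in I$, the set $\Omega(x(s))$ is invariant under the group $\{u(hx'(s)):h\in\R\}$.
\end{lemma}

\begin{proof}
Let $\{O_i\}$ be a countable base for the topology of $\mathcal L_3$, and consider the closed sets
$$
E_{i,j}=\{s\in I:\ \Lambda_t(x(s))\notin O_i\text{ for all }t\ge j\},\qquad j\in\mathbb N.
$$
Almost every $s$ is a density point of each $E_{i,j}$ that contains it. Fix such an $s$, and suppose that $\Lambda_{t_k}(x(s))\to\Lambda$ with $t_k\to\infty$, while $\Lambda'=u(hx'(s))\Lambda\notin\Omega(x(s))$. Then $\Lambda'\in O_i$ and $s\in E_{i,j}$ for some $i,j$. By density, there are points $s_k\in E_{i,j}$ with $e^{3t_k}(s_k-s)\to h$. But then
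$$
\Lambda_{t_k}(x(s_k))=u\bigl(e^{3t_k}(x(s_k)-x(s))\bigr)\,\Lambda_{t_k}(x(s))\to\Lambda'\in O_i,
$$
which contradicts $s_k\in E_{i,j}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alternative}]
Suppose that $x=x(s)$ satisfies Lemma \ref{tangent} and does not diverge on average. Then the time averages of its trajectory have a non-zero weak-$*$ limit, which is a finite $a_t$-invariant measure on $\Omega(x)$. By Poincar\'e recurrence, some $\Lambda\in\Omega(x)$ is a limit point of $a_t\Lambda$ both as $t\to+\infty$ and as $t\to-\infty$.

Choose an orthonormal basis of $\R^2\times\R$ in which $e_1$ is parallel to $(x'(s),0)$ and $e_3=(0,1)$. In this basis, $a_t=\diag(e^t,e^t,e^{-2t})$, and $\Omega(x)$ is invariant under $U=\exp(\R E_{13})$, where $E_{ij}$ are the matrix units. Let $S$ be the group from Lemma \ref{ratner} and $\mathfrak s$ be its Lie algebra. Then $S\Lambda\subset\Omega(x)$.

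\smallskip

\noindent{\em Step 1.} We claim that some $Z\in\mathfrak s$ has $Z_{23}\ne0$. Otherwise, we also have $Z_{21}=[Z,E_{13}]_{23}=0$ for all $Z\in\mathfrak s$, so that $S$ preserves the plane $P$ spanned by $e_1$ and $e_3$. In other words, the coordinate functional $e_2^*$ is a common eigenvector of $S$.

With respect to a basis of $\Lambda$, the stabilizer $S_\Lambda$ consists of integer matrices. Applying any field automorphism of $\mathbb C$ to the coordinates of $e_2^*$ in the dual basis, we therefore obtain another common eigenvector $\xi$ of $S_\Lambda$. The map $g\Lambda\mapsto g[\xi]$ sends the invariant measure on $S\Lambda$ to a $U$-invariant probability measure on complex projective space, whose support contains $[\xi]$. Since every $U$-orbit in projective space converges to a fixed point, Poincar\'e recurrence shows that $[\xi]$ is fixed by $U$. This means that $\xi(e_1)=0$.

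The span of all these conjugates $\xi$ is stable under the automorphisms of $\mathbb C$, and so it is defined over $\Q$. Its annihilator is spanned by vectors of $\Lambda$, contains $e_1$ and is contained in $P$. If the annihilator is $P$, then $a_t\Lambda$ diverges as $t\to+\infty$, since $a_t$ multiplies areas in $P$ by $e^{-t}$. If it is $\R e_1$, then $a_t\Lambda$ diverges as $t\to-\infty$. Both contradict the choice of $\Lambda$.

\medskip

\noindent{\em Step 2.} Since $E_{13}\in\mathfrak s$, Step 1 shows that for every $w\in\R^2$, there is a $Z\in\mathfrak s$ with $\exp(Z_{13}E_{13}+Z_{23}E_{23})=u(w)$. If $t_k\to+\infty$ and $a_{t_k}\Lambda\to\Lambda$, then
$$
a_{t_k}\exp(e^{-3t_k}Z)\Lambda=\exp\bigl(e^{-3t_k}a_{t_k}Za_{-t_k}\bigr)\,a_{t_k}\Lambda\to u(w)\Lambda.
$$
Thus, $u(\R^2)\Lambda\subset\Omega(x)$, and Lemma \ref{horospheres} gives $\Omega(x)=\mathcal L_3$.
\end{proof}

\section{Dini-smooth curves}
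\label{sec:dini}

In this section, we treat the points that diverge on average, which is where the smoothness of the curve matters. We show:

\begin{theorem}
\label{dense}
If $\int_0^1\omega(t)\frac{dt}{t}<\infty$, then $\Omega(x)=\mathcal L_3$ for almost every totally irrational point $x$ of a $C^{1,\omega}$ curve in $\R^2$.
\end{theorem}

In view of Section \ref{sec:background} and Theorem \ref{construction}, this completes the proof of Theorem \ref{smoothness}. The idea is that a trajectory near infinity follows a rational line. When it finally leaves that line, its shape is described by a planar lattice, and as we move along the curve, this planar lattice travels along a horocycle.

Let $L=\{y:m\cdot y+m_0=0\}$ be a rational line, where $(m,m_0)\in\Z^3$ is primitive. We call $H=|m|$ the {\em height} of $L$, and set
$$
\Gamma_L=\{(p,q)\in\Z^2\times\Z:\ m\cdot p+m_0q=0\}.
$$
For a point $x$ at distance $\delta>0$ from $L$, define
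$$
\Delta_L(x)=(H\delta)^{-1/2}\,\{p-qx:\ (p,q)\in\Gamma_L\}.
$$
Choose Euclidean coordinates $(\sigma,\tau)$ in which $L=\{\tau=0\}$. For $\tau>0$,
\begin{equation}
\label{eq:shape}
\Delta_L(\sigma,\tau)=(H\tau)^{-1/2}\,\{(\hat p-q\sigma,\ -q\tau)\},
\end{equation}
where $\hat p\in\R$ depends linearly on $(p,q)\in\Gamma_L$. Since the cross product of a basis of $\Gamma_L$ is $\pm(m,m_0)$, the pairs $(\hat p,q)$ form a lattice of covolume $H$. It follows that $\Delta_L(x)\in\mathcal L_2$. Moreover, the coordinates $\sigma_r=\hat p/q$ of distinct rational points $r,\tilde r\in L$ satisfy
\begin{equation}
\label{eq:farey}
|\sigma_r-\sigma_{\tilde r}|\ge\frac{H}{q(r)\,q(\tilde r)}.
\end{equation}
If $r\in L$ is rational, then $m$ is a primitive vector of $M_r$. Therefore,
\begin{equation}
\label{eq:minimal}
\lambda_1(r)=H\qquad\text{or}\qquad\lambda_2(r)\le H.
\end{equation}

\begin{lemma}
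\label{sweep}
For every non-empty open set $\mathcal O\subset\mathcal L_2$, there are constants $K\ge1$ and $\beta,c>0$ with the following property. Let $L$ be a rational line of height $H$, with coordinates as above. Suppose that $g$ is a $C^1$ function on an interval $J$ and that $h>0$ satisfies
$$
h\le g\le4h,\qquad|g'|\le\beta,\qquad h\le\beta|J|,\qquad Hh\le\beta.
$$
Then at least one of the following holds:

{\em (1)} The set of $\sigma\in J$ with $\Delta_L(\sigma,g(\sigma))\in\mathcal O$ has measure at least $c|J|$.

{\em (2)} There is a rational point $r\in L$ with $|\sigma-\sigma_r|\le K\sqrt{Hh}/q(r)$ for all $\sigma\in J$.
\end{lemma}

\begin{proof}
By compactness of the orthogonal group, there are finitely many non-empty open sets such that each rotated or reflected copy of $\mathcal O$ contains one of them. We may therefore regard $\mathcal O$ as a fixed set in the coordinates of (\ref{eq:shape}).

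Take $R$ from Lemma \ref{horocycles} and set $\kappa=1/(400R)$. Let $\mathcal K$ be the compact set of lattices with no non-zero vector in $(-R,R)\times(-\kappa,\kappa)$. Call $\sigma\in J$ {\em good} if $\Delta_L(\sigma,g(\sigma))\in\mathcal K$ and {\em bad} otherwise.

\smallskip

\noindent{\em Step 1.} If $\sigma$ is bad, then some primitive $(p,q)\in\Gamma_L$ satisfies
$$
|\hat p-q\sigma|\le2R\sqrt{Hh},\qquad|q|\le q_0:=\kappa\sqrt{H/h}.
$$
For small $\beta$, we have $q\ne0$, since otherwise $|\hat p|=|p|\ge1$. For a rational point $r\in L$ with $q(r)\le q_0$, let $I_r$ be the interval centered at $\sigma_r$ of radius
$$
\frac{H}{2q(r)q_0}=\frac{\sqrt{Hh}}{2\kappa\,q(r)}.
$$
By (\ref{eq:farey}), these intervals have disjoint interiors, and each bad point lies in one of the concentric intervals $\frac1{100}I_r$.

If some $\frac1{100}I_r$ meets $J$ and $|I_r|\ge|J|$, then (2) holds with $K=2/\kappa$. If not, then every $I_r$ for which $\frac1{100}I_r$ meets $J$ lies in $3J$. In this case, the bad points have measure at most $\frac3{100}|J|$, and the good points in the middle third of $J$ have measure at least $|J|/4$.

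\medskip

\noindent{\em Step 2.} We show that the latter case leads to (1). By Lemma \ref{horocycles} and compactness, there are a number $T\ge1$ and a neighborhood $W$ of the identity in $\SL_2(\R)$ such that each $\Delta\in\mathcal K$ has $Wn_b\Delta\subset\mathcal O$ for some $|b|\le T-1$.

Let $\sigma$ be a good point in the middle third of $J$ and let $\sigma'=\sigma+bg(\sigma)$ with $|b|\le T$. If $\beta$ is small, then $\sigma'\in J$. By (\ref{eq:shape}),
$$
\Delta_L(\sigma',g(\sigma'))=\diag(\lambda^{-1/2},\lambda^{1/2})\,n_b\,\Delta_L(\sigma,g(\sigma)),\qquad\lambda=\frac{g(\sigma')}{g(\sigma)},
$$
and $|\lambda-1|\le\beta T$. Hence, for small $\beta$, the set in (1) contains an interval of length $c_1h$ within distance $4Th$ of $\sigma$, where $c_1>0$ depends only on $W$. A maximal $10Th$-separated set of good points in the middle third has at least $|J|/(80Th)$ elements, and the intervals they produce are disjoint. This gives (1) with $c=c_1/(80T)$.
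\end{proof}

From now on, $f\in C^{1,\omega}$ and $\int_0^1\omega(t)\frac{dt}{t}<\infty$. Let $F$ be the set of $s\in I$ for which $x(s)$ is totally irrational and diverges on average.

\begin{lemma}
\label{exit}
Let $\mathcal O\subset\mathcal L_2$ be a non-empty open set and $\eta>0$. For almost every $s\in F$, there is a rational line $L$, of height $H$, such that
$$
H^3\dist(x(s),L)<\eta\qquad\text{and}\qquad\Delta_L(x(s))\in\mathcal O.
$$
\end{lemma}

\begin{proof}
Suppose that the set $E\subset F$ where there is no such line has positive measure.

\smallskip

\noindent{\em Step 1. Choosing the lines.} Let $\eps_k=2^{-k}$. By Mahler's criterion, Fubini's theorem and divergence on average, there are times $t_k\ge k$ at which the lattice (\ref{eq:dual}) has a non-zero vector of length at most $\eps_k$, for all $s\in E$ outside a set of measure $2^{-k}$. Write $X_k=e^{t_k}$. For almost every $s\in E$ and all large $k$, we obtain a rational line $L_k=\{y:m_k\cdot y+c_k=0\}$ whose height $H_k=|m_k|$ and distance $\delta_k>0$ from $x(s)$ satisfy
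\begin{equation}
\label{eq:short}
H_k\le X_k,\qquad H_k\delta_k\le\eps_kX_k^{-2}.
\end{equation}
In particular, $H_k^3\delta_k\to0$. Since $x(s)$ is totally irrational, $H_k\to\infty$.

For almost every $s$, the angle between $L_k$ and $x'(s)$ tends to $0$. To see this, fix $\theta>0$ and cut $I$ into finitely many intervals on which $x'$ varies by at most $\theta/2$. If $|m\cdot x'|\ge\theta|m|$ somewhere on such an interval, then $m\cdot x(s)$ is monotone there, with derivative at least $\theta|m|/2$ in absolute value, and it comes near $O(|m|)$ integers. Thus, for each $m\ne0$,
$$
\bigl|\bigl\{s:\ \|m\cdot x(s)\|\le\eps_kX_k^{-2},\ |m\cdot x'(s)|\ge\theta|m|\bigr\}\bigr|\le C_\theta\,\eps_kX_k^{-2}.
$$
It remains to sum over $|m|\le X_k$ and apply the Borel--Cantelli lemma.

Fix a density point $s_0$ of $E$ with these properties. By Lemma \ref{rational-points}, we may also assume that $s_0\notin\mathcal B(X_k,\eps_k^{1/4})$ for large $k$, and that $x_0=x(s_0)$ satisfies part (ii) of that lemma.

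We now suppress the index $k$, and all limits refer to $k\to\infty$. Choose the coordinates so that $x_0=(0,\delta)$. In a neighborhood of $x_0$ independent of $k$, the curve is a graph $\tau=g(\sigma)$. Reversing the $\sigma$-axis if necessary, we have
$$
g(0)=\delta,\qquad g'(0)=\alpha\ge0,\qquad\alpha\to0,\qquad|g'(\sigma)-\alpha|\le C_1\,\omega(|\sigma|).
$$
We will apply Lemma \ref{sweep} twice, on intervals $J$ with
\begin{equation}
\label{eq:small}
J\subset[0,2|J|],\qquad|J|\to0,\qquad H^3h\to0.
\end{equation}
For such intervals and large $k$, alternative (1) is impossible. Indeed, the points it describes correspond to parameters outside $E$, the change of variable from $\sigma$ to $s$ is uniformly bi-Lipschitz, and $s_0$ is a density point of $E$.

\medskip

\noindent{\em Step 2. The first interval.} Define $\ell>0$ by
$$
\ell\,\bigl(\alpha+C_1\omega(\ell)\bigr)=\delta/2.
$$
Then $\ell\to0$ and $\delta/\ell\to0$. On $J=[0,\ell]$, we have $|g'|\le\delta/(2\ell)$ and $\delta/2\le g\le3\delta/2$. Lemma \ref{sweep} with $h=\delta/2$ provides a rational point $r\in L$, with denominator $q$, such that
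\begin{equation}
\label{eq:first}
|\sigma_r|\le\frac{K\sqrt{H\delta}}{q},\qquad\ell\le\frac{2K\sqrt{H\delta}}{q},\qquad|x_0-r|\le\frac{3K\sqrt{H\delta}}{q}.
\end{equation}
By (\ref{eq:short}), $|x_0-r|\le3K\eps_k^{1/2}/(qX_k)$. As $s_0\notin\mathcal B(X_k,\eps_k^{1/4})$, we must have $\lambda_2(r)>X_k\ge H$. From (\ref{eq:minimal}) and (\ref{eq:rho}), we conclude that
$$
\rho:=\rho(r)=H/q^2\le4/H^3\to0.
$$

Set $a=\sqrt{\delta/\rho}$, so that $\sqrt{H\delta}/q=a\rho=\delta/a$. The third inequality in (\ref{eq:first}) reads $|x_0-r|\le3Ka\rho$. By Lemma \ref{rational-points}(ii),
\begin{equation}
\label{eq:dini-used}
\omega(\rho)=o(a).
\end{equation}
The second inequality in (\ref{eq:first}) gives
$$
a\le2K\delta/\ell=4K\bigl(\alpha+C_1\omega(\ell)\bigr)\to0.
$$
Hence, $\ell\le2Ka\rho\le\rho$ and $\omega(\ell)=o(a)$, so the last display improves to $a\le5K\alpha$. We have shown that $\alpha>0$ and
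\begin{equation}
\label{eq:linear}
g'=(1+o(1))\,\alpha\ \text{ on }[0,\rho],\qquad\delta\le25K^2\alpha^2\rho,\qquad|\sigma_r|\le5K^2\alpha\rho.
\end{equation}

\medskip

\noindent{\em Step 3. The second interval.} Let
$$
N=100K^2,\qquad J=[N\alpha\rho,\,2N\alpha\rho],\qquad h=\tfrac34N\alpha^2\rho.
$$
For large $k$, we have $J\subset[0,\rho]$, and (\ref{eq:linear}) shows that $h\le g\le4h$ and $|g'|\le2\alpha$ on $J$. Moreover, $h/|J|\to0$ and $H^3h\le3N\alpha^2\to0$. Thus, (\ref{eq:small}) holds and Lemma \ref{sweep} provides a rational point $\tilde r\in L$ with
\begin{equation}
\label{eq:second}
|\sigma-\sigma_{\tilde r}|\le K\alpha\sqrt{N\rho\tilde\rho}\quad\text{for all }\sigma\in J,\qquad\text{where }\tilde\rho=H/q(\tilde r)^2.
\end{equation}
Applying this to the two endpoints of $J$, we find that $\tilde\rho\ge N\rho/(4K^2)=25\rho$. In particular, $\tilde r\ne r$, and (\ref{eq:farey}) gives $|\sigma_r-\sigma_{\tilde r}|\ge\sqrt{\rho\tilde\rho}$. However, by (\ref{eq:linear}) and (\ref{eq:second}),
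$$
|\sigma_r-\sigma_{\tilde r}|\,\le\,5K^2\alpha\rho+N\alpha\rho+K\alpha\sqrt{N\rho\tilde\rho}\,=\,O(\alpha)\sqrt{\rho\tilde\rho}.
$$
Since $\alpha\to0$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
By Theorem \ref{alternative}, it suffices to consider $x=x(s)$ with $s\in F$. We may assume that $s$ satisfies Lemma \ref{tangent}, as well as Lemma \ref{exit} for all rational $\eta>0$ and all $\mathcal O$ in a countable base.

Choose $\Delta\in\mathcal L_2$ with no non-zero vector parallel to $x'(s)$. There are rational lines $L_j$, with heights $H_j$ and distances $\delta_j$ from $x$, such that $H_j^3\delta_j\to0$ and $\Delta_{L_j}(x)\to\Delta$. Define $t_j\to\infty$ by $e^{-2t_j}=H_j\delta_j$. The image of $\Gamma_{L_j}$ in $\Lambda_{t_j}(x)$ is a primitive sublattice, which consists of the vectors
$$
(y,\,H_j\delta_j\,q),\qquad y=(H_j\delta_j)^{-1/2}(p-qx)\in\Delta_{L_j}(x).
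$$
By (\ref{eq:shape}), the last coordinate is at most $(H_j^3\delta_j)^{1/2}|y|$ in absolute value. Therefore, $\Lambda_{t_j}(x)$ has a basis whose first two vectors converge to a basis of $\Delta\times\{0\}$. Reducing the third vector modulo the first two and passing to a subsequence, we see that $\Omega(x)$ contains a lattice of the form
$$
\Lambda=(\Delta\times\{0\})+\Z\,(w,1),\qquad w\in\R^2.
$$
The orbit $u(\R^2)\Lambda$ is a copy of the torus $\R^2/\Delta$, on which $u(hx'(s))$ acts by translations. By the choice of $\Delta$, this flow is minimal. Hence, Lemma \ref{tangent} gives $u(\R^2)\Lambda\subset\Omega(x)$, and Lemma \ref{horospheres} shows that $\Omega(x)=\mathcal L_3$.
\end{proof}

\begin{remark}
The convergence of $\int_0^1\omega(t)\frac{dt}{t}$ entered only through (\ref{eq:dini-used}), where it kept a typical point out of the disks of radius $\rho(r)\omega(\rho(r))$ around rational points. When the integral diverges, such disks cover almost all of a rational line infinitely often. It is inside them that Lemma \ref{tilt} changes the slope.
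\end{remark}

\begin{thebibliography}{99}

\bibitem{alberti} G.~Alberti, {\em On the structure of singular sets of convex functions}, Calc. Var. Partial Differential Equations 2 (1994), 17--27.

\bibitem{baker} R.~C.~Baker, {\em Dirichlet's theorem on Diophantine approximation}, Math. Proc. Cambridge Philos. Soc. 83 (1978), 37--59.

\bibitem{cheung} Y.~Cheung, {\em Hausdorff dimension of the set of singular pairs}, Ann. of Math. 173 (2011), 127--167.

\bibitem{dani} S.~G.~Dani, {\em Divergent trajectories of flows on homogeneous spaces and Diophantine approximation}, J. Reine Angew. Math. 359 (1985), 55--89.

\bibitem{DS} H.~Davenport and W.~M.~Schmidt, {\em Dirichlet's theorem on diophantine approximation. II}, Acta Arith. 16 (1970), 413--424.

\bibitem{hedlund} G.~A.~Hedlund, {\em Fuchsian groups and transitive horocycles}, Duke Math. J. 2 (1936), 530--542.

\bibitem{IV} O.~Ivrii and T.~Vu, {\em Intersections of fractal sets with rectifiable curves}, preprint, 2026.

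\bibitem{khintchine} A.~Khintchine, {\em \"Uber eine Klasse linearer diophantischer Approximationen}, Rend. Circ. Mat. Palermo 50 (1926), 170--195.

\bibitem{KM} D.~Kleinbock and G.~A.~Margulis, {\em Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2, 171 (1996), 141--172.

\bibitem{KMW} D.~Kleinbock, N.~Moshchevitin and B.~Weiss, {\em Singular vectors on manifolds and fractals}, Israel J. Math. 245 (2021), 589--613.

\bibitem{KSSY} D.~Kleinbock, N.~de Saxc\'e, N.~A.~Shah and P.~Yang, {\em Equidistribution in the space of 3-lattices and Dirichlet non-improvable numbers on planar lines}, arXiv:2106.08860.

\bibitem{KW} D.~Kleinbock and B.~Weiss, {\em Dirichlet's theorem on Diophantine approximation and homogeneous flows}, J. Mod. Dyn. 2 (2008), 43--62.

\bibitem{ratner} M.~Ratner, {\em Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991), 235--280.

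\bibitem{sarnak} P.~Sarnak, {\em Asymptotic behavior of periodic orbits of the horocycle flow and Eisenstein series}, Comm. Pure Appl. Math. 34 (1981), 719--739.

\bibitem{shah} N.~A.~Shah, {\em Equidistribution of expanding translates of curves and Dirichlet's theorem on Diophantine approximation}, Invent. Math. 177 (2009), 509--532.

\bibitem{shah-yang} N.~A.~Shah and P.~Yang, {\em Expanding translates of shrinking submanifolds in homogeneous spaces and Diophantine approximation}, arXiv:1809.05570.

\bibitem{shi-weiss} R.~Shi and B.~Weiss, {\em Invariant measures for solvable groups and Diophantine approximation}, Israel J. Math. 219 (2017), 479--505.

\bibitem{sprindzuk} V.~G.~Sprind\v{z}uk, {\em Metric theory of Diophantine approximations}, Winston, 1979.

\end{thebibliography}

\end{document}
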